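\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theor]{Remark}

\def\mZ{{\mathbb Z}}\def\mQ{{\mathbb Q}}\def\mN{{\mathbb N}}\def\mF{{\mathbb F}}
\def\mA{{\mathbb A}}\def\mB{{\mathbb B}}\def\mK{{\mathbb K}}\def\mD{{\mathbb D}}
\def\bQ{\breve{\mathbb Q}}
\def\CA{{\cal A}}\def\CX{{\cal X}}\def\CY{{\cal Y}}\def\CV{{\cal V}}
\def\CN{{\cal N}}\def\CQ{{\cal Q}}\def\CT{{\cal T}}\def\CO{{\cal O}}
\def\fu{{\mathfrak u}}\def\fg{{\mathfrak g}}\def\fn{{\mathfrak n}}\def\fa{{\mathfrak a}}
\def\Spec{{\rm Spec}\,}\def\Spf{{\rm Spf}\,}\def\Hom{{\rm Hom}}\def\End{{\rm End}}
\def\Aut{{\rm Aut}}\def\GL{{\rm GL}}\def\Stab{{\rm Stab}}\def\Fr{{\rm Fr}}
\def\td{{\rm td}}\def\rk{{\rm rk}}\def\sep{{\rm sep}}\def\et{{\rm et}}
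\def\cris{{\rm cris}}\def\iso{{\rm iso}}
\def\ov#1{\overline{#1}}

\title{On the Mordell-Lang conjecture for isogeny classes\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in positive characteristic, the Mordell-Lang conjecture remains true when the ambient abelian variety is allowed to move in its isogeny class. More precisely, we give a structure theorem for the subvarieties of an abelian scheme which meet the isogeny orbit of a group of finite rank in a dense set. There is no hypothesis on the Newton polygon, on the isotrivial factors, on the degrees of the isogenies or on the $p$-divisibility of the group.
\end{abstract}

\parskip=3pt
\parindent=0pt

\section{Introduction}

Let $F$ be an algebraically closed field of characteristic $p>0$ and let $k\subseteq F$ be the algebraic closure of $\mF_p$. Let $A_0$ be an abelian variety over $F$ and let $\Gamma\subseteq A_0(F)$ be a subgroup such that $\Gamma\otimes\mQ$ has finite dimension. Varieties are irreducible and reduced, and $\Stab(X)$ denotes the reduced translation stabilizer of a subvariety $X$ of an abelian variety. An abelian variety is called {\it isotrivial} if it is isogenous to one which is defined over $k$.

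Our starting point is the following result.

\begin{theor}[Mordell-Lang conjecture; Hrushovski \cite{Hr}]\label{ML}
Suppose that $\Gamma\otimes\mZ_{(p)}$ is finitely generated over $\mZ_{(p)}$. Let $X\subseteq A_0$ be a closed subvariety in which $X\cap\Gamma$ is dense. Then $X/\Stab(X)=b+h({\bf Y}_F)$, where $b$ is a point, $\bf Y$ is a closed subvariety of an abelian variety $\bf B$ over $k$, and $h:{\bf B}_F\to A_0/\Stab(X)$ is a homomorphism with finite kernel.
\end{theor}

For finitely generated groups over the function field of a curve, R\"ossler \cite[Th.~1.3]{Ro} showed that if $X\cap\Gamma$ is dense in $X$, then some translate of $X$ contains a dense set of torsion points. Together with the Manin-Mumford conjecture \cite{PR}, this gives an algebraic proof of Theorem \ref{ML} in that case. Corpet \cite{Co} extended the method. The statement for all groups of finite rank is the {\it full} Mordell-Lang conjecture of Abramovich and Voloch \cite{AV}; see \cite{GM}, \cite{Zi} and \cite{Am} for results towards it.

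All these statements concern a single abelian variety. In characteristic $0$, Pink \cite{Pi} proposed to replace $\Gamma$ by the union of its images under all the isogenies from $A_0$ to the fibres of a family. This is the mixed Andr\'e-Pink-Zannier problem; see \cite{Ga}, \cite{Di} and \cite{RY}. The aim of this text is to study it in characteristic $p$.

Let $S$ be a variety over $F$ and let $\CA\to S$ be an abelian scheme. The {\it isogeny orbit} $\Gamma^\iso\subseteq\CA(F)$ is the set of points $x\in\CA_s(F)$, $s\in S(F)$, such that
\begin{itemize}
\item every simple factor of $\CA_s$ is isotrivial or is isogenous to a factor of $A_0$;
\item $Nx$ lies in the group $\Hom(A_0,\CA_s)\cdot\Gamma$ for some $N\geqslant1$.
\end{itemize}
In particular, $\Gamma^\iso$ contains $\psi(\Gamma)$ for every isogeny $\psi:A_0\to\CA_s$.

Let $K$ be an algebraic closure of $F(S)$ and let $A:=\CA_K$. We shall suppose that $\CA$ has {\it maximal variation}. This means that $A$ is not isogenous to an abelian variety defined over an algebraically closed field $K_1$ with $F\subseteq K_1\subsetneq K$. This is only a normalisation. After a generically finite base change, any abelian scheme is isogenous to the pull-back of one of maximal variation, and the resulting map respects isogeny orbits.

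We need one more notion. Let $C\subseteq K$ be an algebraically closed subfield. Consider the isocrystal of $A$ over the separable closure of a finitely generated extension of $C$. The Lie algebra of its monodromy group has negative slopes, and we write $d(A/C)$ for minus their sum (see section 2). We shall see that if $F\subseteq C$, then
$${\rm trdeg}(K/C)\leqslant d(A/C).$$
We say that $A$ is {\it linear over $C$} if equality holds. By \cite{DA} and \cite{DvH}, we have $d(A/C)=\langle2\rho,\nu\rangle$, where $2\rho$ is the sum of the positive roots of the overconvergent monodromy group and $\nu$ is the slope cocharacter. So a linear family has the dimension which a central leaf would have in a Shimura variety with the same group. For ordinary families, this is Chai's notion of Tate-linearity \cite{Ch}.

Now let $\CX\subseteq\CA$ be a closed subvariety which dominates $S$. Let $X\subseteq A$ be an irreducible component of $\CX_K$ and let $H:=\Stab(X)$. Our main result is the following.

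\begin{theor}\label{main}
If $\CX\cap\Gamma^\iso$ is Zariski dense in $\CX$, then there exist
\begin{itemize}
\item an algebraically closed subfield $K'\subseteq K$, which is algebraically independent from $F$ over $k$;
\item an abelian variety $\bf B$ over $K'$ and a closed subvariety ${\bf Y}\subseteq{\bf B}$;
\item a homomorphism with finite kernel $h:{\bf B}_K\to A/H$;
\item a point $b\in(A/H)(K)$, a positive multiple of which lies in $\Hom(A_{0,K},A/H)\cdot\Gamma$,
\end{itemize}
such that
$$X/H=b+h({\bf Y}_K)$$
and such that $A$ is linear over $\ov{FK'}$.
\end{theor}

Geometrically, $K'$ corresponds to a dominant map from a cover of $S$ to a variety defined over $k$. The generic fibre of this map is linear. Up to an abelian subscheme, a torsion section and a constant section, $\CX$ is pulled back from a family defined over $k$. Such families cannot be excluded. Indeed, if $\CX\subseteq\CA$ is defined over a finite field, then the Frobenius twists of a generic point of $\CX$ are dense and lie in one isogeny orbit.

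If $S$ is a point, then $K'=k$, and we obtain the conclusion of Theorem \ref{ML} for every group of finite rank. When $\dim S>0$, the theorem is not a statement about the individual fibres, since each of them may contain just one point of $\CX\cap\Gamma^\iso$. Notice also that the codimension of $\CX$ is arbitrary.

The first corollary is the extension of \cite[Th.~1.3]{Ro} to isogeny orbits.

\begin{cor}\label{cortors}
If $\CX\cap\Gamma^\iso$ is dense in $\CX$, then there is a point $Q\in A(K)$, with a positive multiple in $\Hom(A_{0,K},A)\cdot\Gamma$, which has the following property. Over a generically finite cover of $S$, the closure of $X+Q$ contains a dense set of points which are torsion in their fibres.
\end{cor}

In the setting of Hecke orbits, the term $\bf Y$ disappears.

\begin{cor}\label{corprime}
Suppose that $A_0$ has no non-zero isotrivial factor. Suppose that the points of $\CX\cap\Gamma^\iso$ whose fibre receives an isogeny of degree prime to $p$ from $A_0$ are dense in $\CX$. Then $X$ is the translate of an abelian subvariety of $A$ by a point with a positive multiple in $\Hom(A_{0,K},A)\cdot\Gamma$.
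\end{cor}

For example, a non-torsion section of a non-constant elliptic surface meets $\Gamma^\iso$ above only finitely many points of the prime-to-$p$ isogeny class of a non-isotrivial elliptic curve $A_0$. The last corollary concerns the base.

\begin{cor}\label{corSp}
Suppose that $\CA$ is principally polarised of relative dimension $g$, with geometric overconvergent monodromy group ${\rm Sp}_{2g}$. Suppose that $A_0$ is not isotrivial and that $\CA_s$ is isogenous to $A_0$ for a dense set of $s\in S(F)$. Then one of the following holds.
\begin{itemize}
\item $\dim S$ is the dimension of the central leaves of $\CA_g$ with the Newton polygon of $A$.
\item Over some extension $\Omega$ of $K$, the variety $A$ is isogenous to the base change of $A_0$ by some embedding $F\to\Omega$.
\end{itemize}
\end{cor}

The closest earlier result on the base which we know is due to Lam and Shankar \cite{LS}. They treat prime-to-$p$ Hecke orbits of ordinary points with big monodromy, in Shimura varieties of Hodge type. We do {\it not} prove that all linear families come from Shimura varieties; see Remark \ref{remopen}.

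The text is organised as follows. In section 2, we attach to an abelian variety with a point a finite-dimensional space of periods, and we compute its degree by means of D'Addezio's parabolicity theorem. This section builds on the local monodromy theory of \cite{Ch} and \cite{DvH} and on the Kummer theory of \cite{Am}. In section 3, we view a generic point of $\CX$ as an ultraproduct of points of $\Gamma^\iso$. These points may be arbitrarily inseparable, and we treat each order of magnitude of inseparability in turn. Two opposite inequalities between degrees of period spaces and transcendence degrees then yield the theorem. The results behind these inequalities are proved in section 4, which does not rely on the arguments of section 3.

The key step of section 4 adapts the argument by which Ax \cite{Ax} shows that certain formal subvarieties are subgroups. Ax-Schanuel statements for formal groups in characteristic $p$ are also studied in \cite{Ko}, \cite{Gr} and \cite{Ex}; we do not use them. The use of separably closed fields and of their perfect cores in this subject goes back to \cite{Hr}.

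\section{Preliminaries}

Let $\bQ:=W(k)[1/p]$. Isocrystals over perfect fields carry a Frobenius $\varphi$. By the Dieudonn\'e-Manin theorem, base change from $k$ to any algebraically closed field is an equivalence on isocrystals. If the slopes of an isocrystal $P$ all have the same sign, we write $\deg P$ for the absolute value of their sum, counted with multiplicities.

We use covariant Dieudonn\'e theory, normalised so that $\mQ_p/\mZ_p$ has slope $0$ and $\mu_{p^\infty}$ has slope $-1$. The degree of the isocrystal of a $p$-divisible group is then its dimension. Up to isogeny, the Dieudonn\'e functor is fully faithful over normal rings with a finite $p$-basis \cite{BM}, and over quotients of perfect rings by finitely generated ideals \cite[Th.~A]{SW}.

\subsection{Monodromy over separably closed fields}

We call a field $E\supseteq k$ {\it admissible} if it is separably closed and has a finite $p$-basis $t_1,\dots,t_e$. We write $e(E):=e$. The field $E^{p^\infty}:=\bigcap_mE^{p^m}$ is algebraically closed. Setting $x_j^{1/p^m}:=1\otimes t_j^{1/p^m}-t_j^{1/p^m}\otimes1$, we have
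$$\bar E\otimes_E\bar E=\bar E[x_1^{1/p^\infty},\dots,x_e^{1/p^\infty}]/(x_1,\dots,x_e).$$
Let $\mA(E):=A_\cris(\bar E\otimes_E\bar E)$ and $\mB(E):=\mA(E)[1/p]$. Explicitly, $\mA(E)$ is the $p$-adically completed direct sum
\begin{equation}\label{basis}
\mA(E)=\widehat{\bigoplus}_{a\in\mN[1/p]^e}\ W(\bar E)\cdot[x]^a/\lfloor a\rfloor!\,.
\end{equation}
Let $I\subseteq\mB(E)$ be the ideal of elements without constant term. We see from (\ref{basis}) that $\varphi$ is injective on $\mB(E)$ and that $\varphi^n\to0$ pointwise on $I$.

If $E_1|E$ is an extension of admissible fields, then $\mB(E)\to\mB(E_1)$ is {\it injective when the extension is separable or finite}. In the first case, a $p$-basis of $E$ extends to one of $E_1$. In the second case, $E_1\subseteq E^{1/p^m}$ for some $m$, and $\mB(E)\to\mB(E^{1/p^m})\simeq\mB(E)$ is $\varphi^m$.

Fix a $p$-divisible group over $E$. Let $\CV$ be its $F$-isocrystal and let $V$ be the isocrystal over $k$ which corresponds to $\CV_{\bar E}$. The descent datum from $\bar E$ to $E$ is a $\varphi$-invariant element
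$$u_E\in\GL(V)(\mB(E)),\qquad u_E\equiv1\bmod I.$$
Since $\varphi^n\to0$ on $I$, we have $u_E-1\in\End(V)_{<0}\otimes I$, where the index refers to slopes. Let $U_E$ be the Zariski closure of $u_E$ in $\GL(V)$ over $\bQ$. By a {\it tensor space} $V'$ we mean a finite sum of spaces $V^{\otimes a}\otimes(V^\vee)^{\otimes b}$. We write $\CV'$ for the corresponding $F$-isocrystal over $E$.

\begin{lemma}\label{lemgroup}
{\rm(a)} $U_E$ is a unipotent group.

{\rm(b)} For every tensor space $V'$, we have $H^0_\cris(E,\CV')=(V')^{U_E}\otimes_{\bQ}W(E^{p^\infty})[1/p]$.
\end{lemma}
\begin{proof}
(a) The ideal of $u_E$ over $W(\bar E)[1/p]$ is $\varphi$-stable, so it is defined over $\bQ$. The ring $A_\cris$ of $\bar E\otimes_E\bar E\otimes_E\bar E$ is $\mA(E)\widehat\otimes_{W(\bar E)}\mA(E)$. It follows that the pair of pull-backs $(u_{01},u_{12})$ of $u_E$ is Zariski dense in $U_E\times U_E$. The cocycle relation $u_{01}u_{12}=u_{02}$ now shows that $U_E$ is a closed submonoid of $\GL(V)$, and hence a subgroup. It lies in $1+\End(V)_{<0}$.

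(b) By descent along $E\to\bar E$, the left side consists of the $v\in V'\otimes W(\bar E)[1/p]$ with ${\rm pr}_1^*v=u_E\,{\rm pr}_2^*v$. It has finite dimension over $W(E^{p^\infty})[1/p]$ (see \cite{Dr} for both facts). It is $\varphi$-stable, so it is spanned by solutions of equations $\varphi^av=p^bv$. These solutions lie in $V'$.
\end{proof}

The Lie algebra $\fu_E$ of $U_E$ is an isocrystal with slopes in $[-1,0)$. Since $\log u_E$ is Zariski dense in $\fu_E$, the $\bQ$-span of the matrix entries of $\log u_E$ is the dual of $\fu_E$. If $E'\subseteq E$ and the $p$-divisible group is defined over $E'$, then $u_{E'}$ maps to $u_E$, so that $U_E\subseteq U_{E'}$. Equality holds if the extension is separable or finite.

\begin{lemma}\label{kunneth}
Let $E|E'$ be a purely inseparable extension of admissible fields, and fix a $p$-divisible group over $E'$. Let $C:=E^{p^\infty}$ and $D:=C[z_1^{1/p^\infty},\dots,z_r^{1/p^\infty}]/(z_1,\dots,z_r)$. Suppose given an isomorphism of left $E$-algebras $E\otimes_{E'}E\simeq E\otimes_CD$.

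{\rm(a)} $U_E$ is normal in $U_{E'}$. The values at $u_{E'}$ of the regular functions on $U_{E'}/U_E$ lie in the image of $A_\cris(D)[1/p]\to\mB(E')$.

{\rm(b)} Suppose that $C\subseteq E'$, that $\Spec D$ is a commutative group scheme, and that the isomorphism comes from a structure of $\Spec D$-torsor on $\Spec E\to\Spec E'$. Then $U_{E'}/U_E$ is commutative.
\end{lemma}
\begin{proof}
As $U_E$ is unipotent, Chevalley's theorem gives a tensor space $V'$ such that $U_E$ is the pointwise stabilizer of $V'':=(V')^{U_E}$.

The horizontal sections of $\CV'$ over $E\otimes_CD$ are computed by the connection over a Cohen ring of $E$, after taking the completed tensor product with $A_\cris(D)$ over $W(C)$. Now $A_\cris(D)$ is topologically free over $W(C)$. So by Lemma \ref{lemgroup}, the space of these sections is $V''\otimes A_\cris(D)[1/p]$.

Hence the descent datum from $E$ to $E'$ acts on $V''$ through a matrix $m$ with entries in $A_\cris(D)[1/p]$. Thus $u_{E'}$ preserves $V''$ and acts on it by the image of $m$. The kernel of the action of $U_{E'}$ on $V''$ is $U_E$, which proves (a).

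In case (b), we apply the same computation to $E\otimes_{E'}E\otimes_{E'}E=E\otimes_CD\otimes_CD$. The cocycle relation becomes $m(z)m(z')=m(z+z')$. So $u_{01}$ and $u_{12}$ commute on $V''$, and we conclude by density.
\end{proof}

\subsection{The periods of pointed abelian varieties}

Let $\Omega$ be an algebraically closed field of infinite transcendence degree over $k$. A subfield is called {\it closed} if it is algebraically closed. It is called {\it large} if it is closed and of infinite transcendence degree. Finite generation is understood over $k$. We write $\td(L/C):={\rm trdeg}(LC/C)$.

A {\it pointed abelian variety} is a pair $M=(A,x)$, where $A$ is an abelian variety over $\Omega$ and $x\in A(\Omega)$. We identify $A$ with $(A,0)$ and we set $M\times M':=(A\times A',(x,x'))$. We say that $M$ and $M'$ are {\it isogenous} if some isogeny $A\to A'$ sends $x$ to a positive multiple of $x'$. We say that $M$ {\it descends} to a closed field $C$ if it is isogenous to a pair defined over $C$.

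Let $A\langle x'\rangle\subseteq A(\Omega)$ be the group of points with a positive multiple in $\Hom(A',A)\cdot x'$. Let $A[C]$ be the union of these groups, over all the pairs $(A',x')$ defined over $C$. Let $\rk(x)$ be the dimension of the smallest algebraic subgroup containing $x$. By Poincar\'e reducibility,
$$\rk(x/x'):=\rk(x,x')-\rk(x')$$
is the least dimension of an abelian subvariety $B\subseteq A$ such that $x\in B+A\langle x'\rangle$. We define $\rk(x/C)$ in the same way, with $A[C]$ in place of $A\langle x'\rangle$.

If $L\subseteq L'$ are finitely generated subfields of $\Omega$, then $\mB(L^\sep)\to\mB(L'^{\,\sep})$ is injective, because $L'L^{1/p^m}|L^{1/p^m}$ is separable for large $m$. For a closed field $C$, let
$$\CQ(C):=\bigcup_L\mB(L^\sep)\subseteq\CQ(\Omega),$$
where $L$ runs through the finitely generated subfields of $C$. The group $\Aut(\Omega)$ acts on $\CQ(\Omega)$, and $\Aut(\Omega/C)$ fixes $\CQ(C)$ pointwise.

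Let $M$ be defined over a finitely generated field $L$. The $p$-divisible group of the $1$-motive $[\mZ\to A]$, $1\mapsto x$, is an extension of $\mQ_p/\mZ_p$ by $A[p^\infty]$. We apply the last subsection to it, and we define the {\it period space}
$$P(M)\subseteq\CQ(\Omega)$$
as the $\bQ$-span of the entries of $\log u_{L^\sep}$. It depends only on the isogeny class of $M$. We have $P(M\times M')=P(M)+P(M')$, and $P(M)\subseteq P(A)+P(M')$ if $x\in A\langle x'\rangle$. Put
$$d(M/C):=\deg\big(P(M)/(P(M)\cap\CQ(C))\big).$$

We shall also need to spread out periods. Choose a smooth $k$-algebra $R\subseteq L$ with fraction field $L$ and with a $p$-basis, over which $M$ extends with constant Newton polygon. Let $R^\et$ be the union of the finite \'etale $R$-subalgebras of $\Omega$ and let $\tilde R$ be its perfection. By \cite{OZ}, the $p$-divisible group of $M$ is isogenous to a constant one over $\tilde R$. Hence $P(M)\subseteq\mA(R)[1/p]$, where $\mA(R):=A_\cris(\tilde R\otimes_{R^\et}\tilde R)$. This ring has the basis (\ref{basis}) over $W(\tilde R)$, so it is a subring of $\mA(L^\sep)$.

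\begin{lemma}\label{kernel}
Let $C$ be a closed field.

{\rm(a)} $P(M)\cap\CQ(C)$ is the kernel of $P(M)\to\mB((CL)^\sep)$. In particular, $d(M/C)=\deg\fu_{(CL)^\sep}$.

{\rm(b)} If $C$ is large, then $P(M)\cap\CQ(C)=P(M)\cap P(\alpha M)$ for some $\alpha\in\Aut(\Omega/k)$ such that $\alpha M$ is defined over $C$.
\end{lemma}
\begin{proof}
(a) The elements of $\CQ(C)$ map to constants and those of $P(M)$ map into $I$. This gives one inclusion.

For the other, enlarge $L$ by finitely many elements of $C$, so that $L$ and $C$ are linearly disjoint over $C_0:=L\cap C$. Let $E':=L^\sep$ and $E:=E'\bar C_0=E'\otimes_{C_0^\sep}\bar C_0$. The extension $(CL)^\sep|E$ is separable. So an element of the kernel has the form $\ell(\log u_{E'})$, where $\ell$ is a linear form which vanishes on $\fu_E$. Lemma \ref{kunneth}(a) applies with $D=\bar C_0\otimes_{C_0^\sep}\bar C_0$. It shows that this element lies in $\mB(C_0^\sep)$.

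(b) The intersection lies in $\CQ(C_1)$ for a closed field $C_1\subseteq C$ of finite transcendence degree. Take $\alpha\in\Aut(\Omega/C_1)$ with $\alpha L\subseteq C$.
\end{proof}

\begin{lemma}\label{inter}
Let $L$ and $C$ be closed fields and suppose that $M$ descends to $L$.

{\rm(a)} $P(M)\cap\CQ(C)\subseteq\CQ(L\cap C)$.

{\rm(b)} If $M$ descends to $C$, then it descends to $L\cap C$.
\end{lemma}
\begin{proof}
We may assume that $L$ and $C$ have finite transcendence degree. Let $G$ be the group generated by $\Aut(\Omega/L)$ and $\Aut(\Omega/C)$. We first recall the standard fact that for some $\alpha\in G$, the field $\alpha L$ is independent from $L$ over $L\cap C$.

Let $s$ be a transcendence basis of $L$, and choose $\alpha\in G$ so that the locus $Z$ of $\alpha s$ over $\ov{LC}$ has maximal dimension. An element of $\Aut(\Omega/L)$ makes $\alpha s$ independent from $C$ over $L$. So by maximality, the locus of $\alpha s$ over $L$ has the same dimension as $Z$, which means that $Z$ is defined over $L$. Likewise $Z$ is defined over $C$, and hence over $L\cap C$. This proves the fact.

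(a) An element of $P(M)\cap\CQ(C)$ is fixed by $G$, so it lies in $\CQ(\alpha L)$. For $L_1\subseteq L$ finitely generated, the extension $(\alpha(L)L_1)^\sep|((L\cap C)L_1)^\sep$ is separable. Now apply Lemma \ref{kernel}(a).

(b) The group $G$ fixes the isogeny class of $M$. So a model of $M$ over $L$ is isogenous to a pair defined over $\alpha L$. Spread this pair out over a variety $T$ over $L\cap C$, and spread the isogeny out over a generically finite cover of $T_L$. Then specialise above a general point of $T(L\cap C)$.
\end{proof}

Thus there is a least closed field $L_M$ to which $M$ descends. If $A$ is defined over $L_A$, then $L_M=\ov{L_A(x)}$. Applying (b) to the abelian subvariety generated by a multiple of a point, we get
\begin{equation}\label{intpoints}
A[L]\cap A[C]=A[L\cap C].
\end{equation}
Applying this to the quotients of $A$, we see that $\rk(x/C)=\rk(x/L\cap C)$ if $M$ descends to $L$.

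\begin{prop}\label{blocks}
{\rm(a)} There is a family of linearly independent subspaces of $\CQ(\Omega)$, called {\rm blocks}, such that for every abelian variety $A$, the space $P(A)$ is a finite sum of blocks. If $C$ is large, then $P(A)\cap\CQ(C)$ is also a sum of blocks.

{\rm(b)} If $C$ is large and $M=(A,x)$, then $d(M/C)=d(A/C)+\rk(x/C)$.
\end{prop}
\begin{proof}
Choose $R$ as above, and descend $R$ and $M$ to a finite field. Let $\mD(M)$ be the $F$-isocrystal of $M$. We use the following results.
\begin{itemize}
\item $\mD(M)$ is overconvergent, and $\mD(A)$ is semisimple as an overconvergent $F$-isocrystal (see \cite{Am}).
\item Given an overconvergent $F$-isocrystal with constant slopes on a smooth variety, the monodromy group of the convergent isocrystal is the stabilizer of the slope filtration in the monodromy group of the overconvergent isocrystal \cite[Th.~1.1.1]{DA}.
\item For an abelian variety $B$ over a field which is finitely generated over $\mF_p$, we have $\End(B[p^\infty])=\End(B)\otimes\mZ_p$ \cite[Th.~2.6]{dJ}.
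\end{itemize}
Let $\fg^c(M)\subseteq\fg(M)\subseteq\End(V)$ be the Lie algebras of the Tannaka groups of $\mD(M)$, as a convergent and as an overconvergent $F$-isocrystal. Forgetting the Frobenius structure replaces these groups by normal subgroups with commutative quotients. The Lie algebras of the quotients have slope $0$. So the second result gives $\fg^c(M)_{<0}=\fg(M)_{<0}$.

Write $U:=U_{L^\sep}$. We claim that
\begin{equation}\label{negative}
\fu_{L^\sep}=\fg(M)_{<0}
\end{equation}
(compare \cite[\S3]{DvH}). The descent datum is a tensor automorphism, which gives the inclusion $\subseteq$. Conversely, let $V'$ be a tensor space. The vectors of $(V')^U$ are horizontal over $R^\et$, because $\mA(R)\subseteq\mA(L^\sep)$. Each isoclinic part of $(V')^U$ is Galois-stable, so it comes from a convergent sub-$F$-isocrystal. The algebra $\fg^c(M)_{<0}$ preserves this part and lowers slopes, so it kills it. As $U$ is the pointwise stabilizer of some $(V')^U$, the claim follows.

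(a) The algebra $\fg=\fg(A)$ is reductive and its centre has slope $0$. Let $\fa$ run through the minimal $\varphi$-stable ideals of $[\fg,\fg]$ with $\fa_{<0}\neq0$. By (\ref{negative}), we have $P(A)=\bigoplus_\fa\fa_{<0}^\vee$. We call these summands the blocks of $A$.

The blocks do not depend on $R$. Indeed, the sum of the ideals $\fa$ is the subalgebra generated by $\fg_{<0}$ and $\fg_{>0}$. Enlarging $R$ replaces $\fg$ by a reductive subalgebra with the same negative part. Its positive part is then also the same, since the two parts have equal dimensions.

The surjection $\fg(A\times A')\to\fg(A)$ maps each minimal ideal either to zero or isomorphically onto a minimal ideal. So the blocks of $A$ are blocks of $A\times A'$, and distinct blocks are linearly independent. The last assertion of (a) now follows from Lemma \ref{kernel}(b).

(b) We first show that
\begin{equation}\label{kummer}
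\deg P(M)=\deg P(A)+\rk(x).
\end{equation}
We may assume that the multiples of $x$ are dense in an abelian subvariety $B$, defined over our base. The kernel of $\fg(M)\to\fg(A)$ is the fibre of a subobject $\CN\subseteq\mD(B)$. The object $\mD(B,x)/\CN$ lies in the Tannakian category generated by $\mD(A)$, so it is semisimple.

Suppose that $\CN\neq\mD(B)$. Then some morphism $\mD(B,x)\to\mD(B)$ is non-zero on $\mD(B)$. So a non-zero element of $\End(B)\otimes\mQ_p$ kills the Kummer class of $x$. But $\psi\mapsto\psi(x)$ embeds $\End(B)$ in the Mordell-Weil group of $B$. This group is finitely generated, so the Kummer map is injective on its tensor product with $\mQ_p$. This is a contradiction. Hence $\CN=\mD(B)$, and (\ref{kummer}) follows from (\ref{negative}).

By Lemma \ref{kernel}(b), for every sufficiently big $M'=(A',x')$ over $C$ we have
$$d(M/C)=\deg P(M\times M')-\deg P(M'),\qquad d(A/C)=\deg P(A\times A')-\deg P(A'),$$
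and also $\rk(x/C)=\rk(x/x')$. Now apply (\ref{kummer}) to $M\times M'$ and to $M'$.
\end{proof}

\section{Proof of Theorem \ref{main} \& its corollaries}

We shall use the following two inequalities, which are proved in section 4.

\begin{theor}\label{ineq}
{\rm(a)} Let $E'\subseteq E$ be admissible fields with $E^{p^\infty}\subsetneq E'$. Then for every $p$-divisible group over $E'$, we have
$$\deg\fu_{E'}-\deg\fu_E\leqslant e(E')-1.$$
{\rm(b)} For every abelian variety $A$ over $\Omega$ and every closed field $C$, we have $\td(L_A/C)\leqslant d(A/C)$.
\end{theor}

Clearly $\td(L_M/L_AC)\leqslant\rk(x/C)$. So (b) and Proposition \ref{blocks}(b) give
\begin{equation}\label{torelli}
\td(L_M/C)\leqslant d(M/C)\quad\text{for every large field }C.
\end{equation}

\subsection{The scales of inseparability}

We first embed $F$ in the algebraic closure of the function field of a curve. Let $(\theta_j)$ be a transcendence basis of $F|k$. Take indeterminates $t$, $(a_j)$ and $(b_l)_{l\in\mN}$ over $F$, and let
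$$k':=\ov{k(b_l,\,a_j,\,\theta_j-a_jt)},\qquad\mK:=k'(t)^\sep,\qquad F':=\bar\mK\supseteq F.$$
Then $F\cap k'=k$. Indeed, let $f\in F\setminus k$. After replacing $f$ by some $f^{p^m}$ with $m\in\mZ$, we may assume that $f\in k(\theta)^\sep$ and $df\neq0$. The derivation $\partial_t+\sum a_j\partial_{\theta_j}$ of $k(\theta,a,b,t)^\sep$ kills the elements which lie in $k'$, and it does not kill $f$.

Suppose from now on that $\CX\cap\Gamma^\iso$ is dense in $\CX$. Choose an ultrafilter on this set, which contains the trace of every dense open subset of $\CX$. We denote the indices by $i$ and ultrapowers by a star. The words ``almost all'' refer to the ultrafilter. Let
$$\Omega:={}^*F',\qquad\Omega^s:={}^*\mK,\qquad\Omega_\infty:={}^*k'.$$
The field $\Omega^s$ is admissible, with $p$-basis $t$. Every $n\in{}^*\mZ$ defines an automorphism $\Fr^n:(f_i)\mapsto(f_i^{p^{n_i}})$ of $\Omega$.

A {\it scale} is an element of the totally ordered group ${}^*\mZ/\mZ$. We fix a representative of each scale, the zero scale being represented by $0$. For a scale $n$, put
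$$\Omega_{\geqslant n}:=\Fr^n(\ov{\Omega^s}),\qquad\Omega_{>n}:=\Fr^n\big((\Omega^s)^{p^\infty}\big),\qquad t_n:=\Fr^n(t).$$
These fields are large and contain $\Omega_\infty$. We have $t_n\in\Omega_{\geqslant n}\setminus\Omega_{>n}$, and $\Omega_{\geqslant n'}\subseteq\Omega_{>n}$ if $n'>n$. We also have $F'\cap\Omega_{>0}=k'$ and ${}^*F\cap\Omega_\infty={}^*k$.

Every element of $\Omega\setminus\Omega_\infty$ lies in $\Omega_{\geqslant n}\setminus\Omega_{>n}$ for a unique scale $n$. So a closed field $L\not\subseteq\Omega_\infty$ of finite transcendence degree has a scale, namely the least scale of the elements of a transcendence basis. Repeating this with $L\cap\Omega_{>n}$, we reach $L\cap\Omega_\infty$ in finitely many steps.

It then follows from Lemma \ref{inter} that each element of $P(M)\setminus\CQ(\Omega_\infty)$ lies in $\CQ(\Omega_{\geqslant n})\setminus\CQ(\Omega_{>n})$ for a unique $n$. In the same way, each point of $A(\Omega)\setminus A[\Omega_\infty]$ lies in $A[\Omega_{\geqslant n}]\setminus A[\Omega_{>n}]$ for a unique $n$, which we call its scale. Put
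$$d_n(M):=d(M/\Omega_{>n})-d(M/\Omega_{\geqslant n}).$$
We call $n$ a {\it jump} of $M$ if $d_n(M)\neq0$. There are finitely many jumps.

Let $\gamma\in A_0^q(F)$, with $q\geqslant1$, be a tuple of elements of $\Gamma$ which span $\Gamma\otimes\mQ$. Let
$$M_0:=(A_0^q,\gamma),\qquad\delta:=d(M_0/k').$$
The pair $\Fr^nM_0$ is defined over $\ov{\Omega_\infty(t_n)}$. By Lemma \ref{inter}, we have $d_n(\Fr^nM_0)=\delta$, and this pair has no other jump.

A pair $M=(A,x)$ over $\Omega$ is the ultraproduct of pairs $M_i=(A_i,x_i)$ over $F'$. Let $\CT$ be the class of pairs with the following property: for almost all $i$, each simple factor of $A_i$ is isotrivial or isogenous to a factor of $A_0$, and $x_i\in A_i\langle\gamma\rangle$. This class contains $M_0$ and is stable under products and isogenies. It is also stable under every $\Fr^n$, because a pair over $F'$ is isogenous to its Frobenius twists.

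\begin{prop}\label{onescale}
Let $M\in\CT$. Let $L$ be a closed field of finite transcendence degree which contains $L_M$ and $t_n$. Then
$$d_n(M)\leqslant\delta-1+\td(L\cap\Omega_{\geqslant n}/\Omega_{>n}).$$
\end{prop}
\begin{proof}
Applying $\Fr^{-n}$, we may assume that $n=0$. Let
$$C:=\Omega_{>0},\qquad Y:=\ov{(L\cap\Omega_{\geqslant0})C},\qquad P:=P(M)\cap\CQ(\Omega_{\geqslant0}).$$
By Lemmas \ref{inter}(a) and \ref{kernel}(b), we have $P\subseteq P(M')$ for a pair $M'$ over $Y$. Twisting $M'$ by a finite power of Frobenius, we may assume that it is defined over a finitely generated field $L'\subseteq Y\cap\Omega^s$ which contains $t$.

Let $E':=(CL')^\sep$. Then $C\subsetneq E'\subseteq\Omega^s$ and $e(E')\leqslant\td(Y/C)$. By Lemma \ref{kernel}(a), the image of $P$ in $\mB(E')$ has degree $d_0(M)$. By Theorem \ref{ineq}(a), applied to $M'$, the kernel of the map from this image to $\mB(\Omega^s)$ has degree at most $e(E')-1$. So it suffices to show that {\it the image of $P$ in $\mB(\Omega^s)$ has degree at most $\delta$.}

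Spread out $M'$ over a ring $R'\subseteq L'$, and $M$ over a ring $R\supseteq R'$, as in subsection 2.2. The inclusion $R\to\Omega$ is the ultraproduct of $k$-homomorphisms $R\to F'$. Extend these to homomorphisms $f_i:\tilde R\to F'$. Their ultraproduct differs from the inclusion of $\tilde R$ by an $R$-automorphism of $\tilde R$. After composing with its inverse, we may assume that the ultraproduct is the inclusion.

For almost all $i$, we have $f_i(R')\subseteq\mK$, so $f_i$ induces a map $P\to\mB(\mK)$. Let $\mK_i$ be a sufficiently big finite extension of $\mK$. In $\mB(\mK_i)\supseteq\mB(\mK)$, the image of $P(M)$ is the span of the periods of $M_i$. As $M\in\CT$, it is contained in the image of $P(M_0)$, which has degree $\delta$. Hence the kernel $P_i$ of $P\to\mB(\mK)$ satisfies $\deg(P/P_i)\leqslant\delta$.

Fix a maximal order in the semisimple $\mQ_p$-algebra $\End_\varphi(P)$. Each $P_i$ is the image of an idempotent $\pi_i$ of this order. By compactness, the $\pi_i$ have a limit $\pi$ along the ultrafilter. Close idempotents are conjugate, so $\deg(P/\pi P)\leqslant\delta$.

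It remains to see that $\pi P$ maps to zero in $\mB(\Omega^s)$. Let $\xi\in\pi P\cap\mA(R')$ and let $a\geqslant1$. For almost all $i$, we have $\xi-\pi_i\xi\in p^a\mA(R')$, and therefore $f_i(\xi)\in p^a\mA(\mK)$. Now expand the image of $\xi$ in $\mA(\Omega^s)/p^a$ in the basis (\ref{basis}) attached to $t$. This expansion is finite, and it is obtained by finitely many operations on truncated Witt vectors and divided powers. Its coefficients are therefore the ultraproducts of those of the $f_i(\xi)$, so they vanish. As $a$ is arbitrary, the image of $\xi$ is zero.
\end{proof}

For a finite set of scales $N$ and a closed field $C$, we write
$$M_N:=M\times\prod_{n\in N}\Fr^nM_0,\qquad\gamma_N:=(\Fr^n\gamma)_{n\in N},\qquad C_N:=\ov{C(t_n:n\in N)}.$$

\begin{prop}\label{equality}
Let $M\in\CT$. Let $m$ be a scale or $\infty$, and let $C$ be $\Omega_{>m}$ or $\Omega_\infty$ accordingly. Let $N$ be a finite set of scales $\leqslant m$, which contains all the jumps $\leqslant m$ of $M_N$. Then
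$$\td(L_M/C_N)=d(M/C_N)=d(M_N/C)-\delta|N|,$$
and
$$P(M_N)\cap\CQ(C_N)=\big(P(M_N)\cap\CQ(C)\big)+\sum_{n\in N}P(\Fr^nM_0).$$
\end{prop}
\begin{proof}
Let $L$ be the closed field generated by $L_{M_N}$ and the $t_n$, $n\in N$. The $t_n$ are algebraically independent over $C$, and $\ov{LC}=\ov{L_MC_N}$. Since the fields $\Omega_{\geqslant n}$ and $\Omega_{>n}$ form a chain above $C$, we have
$$\sum_{n\in N}\td(L\cap\Omega_{\geqslant n}/\Omega_{>n})\leqslant\td(L/C)=|N|+\td(L_M/C_N).$$
Proposition \ref{onescale} and (\ref{torelli}) now give
$$d(M_N/C)=\sum_{n\in N}d_n(M_N)\leqslant\delta|N|+\td(L_M/C_N)\leqslant\delta|N|+d(M/C_N).$$
On the other hand, $\sum_{n\in N}P(\Fr^nM_0)$ is contained in $P(M_N)\cap\CQ(C_N)$, and its image modulo $\CQ(C)$ has degree $\delta|N|$. So
$$\delta|N|+d(M/C_N)\leqslant d(M_N/C).$$
All these inequalities are therefore equalities, which proves both assertions.
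\end{proof}

\begin{remark}\label{applies}
Let $M=(A,y)\in\CT$. Suppose that $N$ contains the jumps $\leqslant m$ of $A$. Suppose also that either $y=0$, or $y\in A[\Omega_{\geqslant m}]$ and $m\in N$. Then the hypothesis of Proposition \ref{equality} holds.

Indeed, let $n\leqslant m$ be a scale which is not in $N$. By Proposition \ref{blocks}(a), $n$ is not a jump of the abelian variety underlying $M_N$. Let $N':=\{n'\in N\,|\,n'<n\}$. The rank of $(y,\gamma_N)$ over $\Omega_{>n}$, or over $\Omega_{\geqslant n}$, is that of $\gamma_{N'}$. In both cases it equals $\rk(\gamma_{N'}/\Omega_\infty)$, because $(\Omega_\infty)_{N'}\cap\Omega_{\geqslant n}=\Omega_\infty$. By Proposition \ref{blocks}(b), $n$ is not a jump of $M_N$.
\end{remark}

\subsection{End of proof}

The ultraproduct of the points of $\CX\cap\Gamma^\iso$ is a point $x\in\CX({}^*F)$, which is generic over $F$. We embed $K$ in ${}^*F\subseteq\Omega$, in such a way that $X$ is the locus of $x$ over $K$. From now on, $A$ again denotes $\CA_K$. We have $(A,x)\in\CT$, and maximal variation means that $K=\ov{FL_A}$.

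\begin{prop}\label{expansion}
Let $(A,y)\in\CT$. Suppose that the locus $Z$ of $y$ over $K$ has finite stabilizer. Then
$$y\in A[\Omega_\infty]+\sum_nA\langle\Fr^n\gamma\rangle,$$
where $n$ runs through the scales.
\end{prop}
\begin{proof}
The abelian subvarieties $B$ of $A_\Omega$ are defined over $K$, and $y$ is generic in $Z$. Hence
\begin{equation}\label{nocoset}
y+B\subseteq Z_\Omega\quad\Longrightarrow\quad B=0.
\end{equation}

{\it Step 1. Let $y'\in y+\sum_nA\langle\Fr^n\gamma\rangle$ be a point of scale $m$. Then $y'\in A\langle\Fr^m\gamma\rangle+A[\Omega_{>m}]$.}

We have $(A,y')\in\CT$. Let $C:=\Omega_{>m}$. Let $N$ be a finite set of scales $\leqslant m$, which contains $m$ and the jumps $\leqslant m$ of $A$. We take $N$ so big that the field $\Lambda:=\ov{L_AC_N}$ contains $K$ and that $y-y'\in A(\Lambda)$.

By Remark \ref{applies}, Proposition \ref{equality} applies to $(A,y')$ and to $(A,0)$. Subtracting the two equalities and using Proposition \ref{blocks}(b), we obtain
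$$\td(\Lambda(y')/\Lambda)=\rk\big((y',\gamma_N)/C\big)-\rk(\gamma_N/C).$$
The right side is the dimension of an abelian subvariety $B$ with $y'\in B+A\langle\gamma_N\rangle+A[C]$. The coset $y'+B$ is defined over $\Lambda$, so it is the locus of $y'$ over $\Lambda$. Hence $y+B$ is the locus of $y$ over $\Lambda$, and $B=0$ by (\ref{nocoset}).

We may thus write $y'=\sum_{n\in N}v_n+v$, with $v_n\in A\langle\Fr^n\gamma\rangle$ and $v\in A[C]$. Since $y'\in A[\Omega_{\geqslant m}]$, the point $\sum_{n<m}v_n$ lies in $A[\Omega_{\geqslant m}]$. It then lies in $A[\Omega_\infty]$ by (\ref{intpoints}). This completes Step 1.

{\it Step 2.} Suppose that the proposition is false. By repeating Step 1, we obtain scales $m_1<m_2<\cdots$ and decompositions
$$y=y_1+\dots+y_j+y'_j,\qquad y_j\in A\langle\Fr^{m_j}\gamma\rangle\setminus A[\Omega_\infty],\qquad y'_j\in A[\Omega_{>m_j}].$$
Let $K_j:=\ov{K\Omega_\infty(t,t_{m_1},\dots,t_{m_j})}$ and let $Z_j$ be the locus of $y'_j$ over $K_j$. It is a translate of the locus of $y$ over $K_j$. So its stabilizer is finite by (\ref{nocoset}), and $\dim Z_j$ does not increase with $j$. Choose $j$ such that $\dim Z_{j-1}=\dim Z_j$, and such that $m:=m_j$ is neither $0$ nor a jump of $A$. Let $C:=\Omega_{>m}$.

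We claim that $t_m$ is transcendental over $K_{j-1}C$. Choose a finite set $N$ of scales $<m$, which contains the jumps $<m$ of $A$ and satisfies $K_{j-1}\subseteq\ov{L_AC_N}$. Let $N':=N\cup\{m\}$. By Remark \ref{applies}, $m$ is not a jump of $A_N$. So modulo $\CQ(C)$, the spaces $P(A_N)$ and $P(\Fr^mM_0)$ have zero intersection. This gives $d(A_{N'}/C)=d(A_N/C)+\delta$. Proposition \ref{equality} now shows that $\td(L_A/C_{N'})=\td(L_A/C_N)$, which proves the claim.

The point $y_j$ is rational over $K_j$. It is not rational over $K_{j-1}$, for otherwise the claim and (\ref{intpoints}) would put it in $A[\Omega_\infty]$. So its locus over $K_{j-1}$ is a curve $T$. The point $y'_j$ is rational over $\ov{K_{j-1}C}$, so by the claim it is independent from $K_j$ over $K_{j-1}$.

Since $y'_{j-1}=y_j+y'_j$, we obtain $Z_{j-1}=T+Z_j$. As the dimensions agree, all the translates of $Z_j$ by points of $T$ coincide. So $Z_j$ has infinite stabilizer, which is a contradiction.
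\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The fields $\Fr^n(F)$, for the various scales $n$, are algebraically independent over ${}^*k$. Indeed, distinct monomials of bounded degree in the $\theta_j^{p^n}$ remain distinct monomials in the $\theta_j$ when the exponents $n$ are far enough apart. Let $L_1$ be the closed field generated by ${}^*k$ and by the $\Fr^n(F)$ with $n\neq0$. The same argument shows that $L_1$ is independent from $F$ over $k$. We set
$$K':=K\cap L_1.$$

We first deal with the base. Let $C:=\Omega_\infty$ and let $N$ be a finite set of scales which contains the jumps of $A$. The pair $(A,0)$ also lies in the class $\CT$ attached to $\gamma=0$, and we apply Proposition \ref{equality} with that choice. Together with Proposition \ref{blocks}(a), it shows that
\begin{equation}\label{whichblocks}
\text{each block of }P(A)\cap\CQ(C_N)\text{ lies in }\CQ(\Omega_\infty)\text{ or in some }P(\Fr^nA_0).
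\end{equation}
We have $K\cap\Omega_\infty\subseteq{}^*k$. So by Lemma \ref{inter}(a), such a block lies in $\CQ(F)$ or in $\CQ(K')$. Hence $d(A/\ov{FK'})\leqslant d(A/C_N)$.

The union of the fields $C_N$ contains $FL_1$. So for $N$ big enough, Theorem \ref{ineq}(b) and Proposition \ref{equality} give
$$\td(K/FK')\leqslant d(A/\ov{FK'})\leqslant d(A/C_N)=\td(L_A/C_N)\leqslant\td(K/FL_1)\leqslant\td(K/FK').$$
Equality holds throughout. This shows that $A$ is linear over $\ov{FK'}$. It also shows that $K$ is independent from $FL_1$ over $FK'$. As $F$ is independent from $L_1$ over $k$, we conclude that {\it $K$ and $L_1$ are independent over $K'$.}

We now deal with the fibre. Let $\bar A:=A/H$ and let $\bar x$ be the image of $x$. Choose a homomorphism $\bar A\to A$ with finite kernel, and apply Proposition \ref{expansion} to the image of $\bar x$. We obtain
$$\bar x=b+z_\infty+\sum_{n\neq0}z_n,\qquad b\in\bar A\langle\gamma\rangle,\quad z_\infty\in\bar A[\Omega_\infty],\quad z_n\in\bar A\langle\Fr^n\gamma\rangle.$$
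All the terms other than $z_\infty$ are rational over ${}^*F$. So $z_\infty\in\bar A[{}^*k]$ by (\ref{intpoints}), and $z:=\bar x-b$ lies in $\bar A[L_1]$.

After adding a torsion point to $b$, we may assume that the multiples of $z$ are dense in an abelian subvariety $B\subseteq\bar A$. The pair $(B,z)$ descends to $L_1$ and $B$ is defined over $K$. By Lemma \ref{inter}(b), there are an abelian variety $\bf B$ over $K'$ and an isogeny $h:{\bf B}_K\to B$. Choose $z'$ with $h(z')=z$. Then $z'\in{\bf B}(L_1)$.

Let $\bf Y$ be the locus of $z'$ over $K'$. By the independence of $K$ and $L_1$, the locus of $z'$ over $K$ is ${\bf Y}_K$. Since $b\in\bar A(K)$, we conclude that $X/H=b+h({\bf Y}_K)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cortors}]
By Poincar\'e reducibility, $-b$ lifts to a point $Q\in A\langle\gamma\rangle$. Spread out ${\bf Y}\subseteq{\bf B}$ over a $k$-variety, and let $\CY$ be the total space of $\bf Y$. The set $\CY(k)$ consists of torsion points and is dense in $\CY_F$. As $K'$ is independent from $F$, the total space of ${\bf Y}_K$ over a cover of $S$ dominates $\CY_F$. So it contains a dense set of torsion points. This property passes to the image under $h$, and then to the inverse image under $A\to A/H$, which is $X+Q$.
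\end{proof}

\begin{proof}[Proof of Corollary \ref{corprime}]
We run the proof of Theorem \ref{main} with the given dense set as the set of indices. Replacing $t$ by some $t^{1/p^a}$, we may assume that $A_0$ has a model over $\mK$. This does not change the fields $\Omega_{\geqslant n}$ and $\Omega_{>n}$.

The fibres $\CA_{s_i}$ are quotients of $A_0$ by \'etale subgroups, so they have models over $\mK$. Their polarisations are then defined over $\mK$. Hence $A$ has a model over $\Omega^s$, and the isogenies induce an isomorphism $A[p^\infty]\simeq A_0[p^\infty]$ over $\Omega^s$.

Let $\pi\in\End(A)\otimes\mQ$ be a non-zero idempotent. It induces idempotents $\pi_i\in\End(A_0)\otimes\mQ$, which are $p$-adically bounded. Their limit in $\End(A_0)\otimes\mQ_p$ corresponds to $\pi$, and it is conjugate to almost all the $\pi_i$. So for some $i$, the groups $(\pi A)[p^\infty]$ and $(\pi_iA_0)[p^\infty]$ are isogenous over $\Omega^s$.

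The variety $\pi_iA_0$ is not isotrivial, so it does not descend to $k'$, by Lemma \ref{inter}(b). Theorem \ref{ineq}(b) shows that it has $\fu_\mK\neq0$. As $\Omega^s|\mK$ is separable, $\pi A$ has $\fu_{\Omega^s}\neq0$. Thus every simple factor of $A$ descends to $\Omega_{\geqslant0}$, but not to $\Omega_{>0}$. It follows that no simple factor descends to $\ov{\Omega_\infty(t_n)}$ with $n\neq0$. So $z_\infty$ and the $z_n$ are torsion points, and $X/H$ is a point of $\bar A\langle\gamma\rangle$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corSp}]
Take for $\CX$ the zero section, and take the given dense set as the set of indices. By \cite[Th.~II]{DvH} and (\ref{negative}), we have $\fg(A)_{<0}=(\mathfrak{sp}_{2g})_{<0}$. So $P(A)$ is a single block. Its degree $\langle2\rho,\nu\rangle$ is the dimension of the central leaves \cite{Oo}. Let $C_N$ be as in (\ref{whichblocks}).

If $P(A)\not\subseteq\CQ(C_N)$, then
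$$\dim S\geqslant\td(L_A/C_N)=d(A/C_N)=\deg P(A)\geqslant d(A/F)\geqslant\dim S,$$
and we are in the first case.

Otherwise, (\ref{whichblocks}) and Theorem \ref{ineq}(b) show that $A$ descends to ${}^*k$ or to some $\Fr^n(F)$. The former is impossible, because $A_0$ is not isotrivial. So $\Fr^{-n}A$ is isogenous to an abelian variety $A_1$ over $F$. Looking at almost any index $i$, we see that $A_1$ is isogenous to $A_0$. So $A$ is isogenous to $\Fr^nA_0$.
\end{proof}

\section{Loss of monodromy in inseparable extensions}

In this section we prove Theorem \ref{ineq}. Only the notions of section 2 are used. The idea is to kill the commutative quotients of the monodromy group one after the other, and to keep track of the degree of imperfection.

\begin{prop}\label{split}
Fix a $p$-divisible group over an admissible field $E'$. Let $\chi:\fu_{E'}\to\fn$ be a $\varphi$-equivariant surjection onto a commutative Lie algebra and let $r:=\deg\fn$. There is a purely inseparable extension $E_\infty|E'$ with the following properties.

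{\rm(a)} For an admissible field $E\supseteq E'$, we have $\chi(\fu_E)=0$ if and only if $E_\infty\subseteq E$.

{\rm(b)} $e(E')-r\leqslant e(E_\infty)\leqslant e(E')$.

{\rm(c)} If $E_\infty^{p^\infty}\subseteq E'$, then $e(E_\infty)=e(E')-r$ and $\fu_{E_\infty}\supseteq[\fu_{E'},\fu_{E'}]$.
\end{prop}
\begin{proof}
The slopes of $\fn$ lie in $[-1,0)$. So $\fn$ is the isocrystal of a connected $p$-divisible group $\CN=\Spf k[[z]]$, where $z=(z_1,\dots,z_r)$. Its Tate module is the group scheme
$$T=\Spec k[z^{1/p^\infty}]/(z)=\varprojlim T_m,\qquad T_m:=\Spec k[z^{1/p^m}]/(z).$$
Here $T_m$ is the kernel of the Frobenius morphism $\CN^{(p^{-m})}\to\CN$. By \cite[Th.~A]{SW}, for every admissible field $E$ we have
$$(\fn\otimes\mB(E))^{\varphi=1}=T(\bar E\otimes_E\bar E)[1/p].$$
After multiplying $\chi$ by a power of $p$, we may therefore view $\chi(\log u_{E'})$ as an element $c$ of $T(\bar E'\otimes_{E'}\bar E')$. The groups of points of $T$ are torsion-free, so $c$ is a cocycle. It defines a $T$-torsor over $E'$, together with an $\bar E'$-point.

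Let $E_m\subseteq E'^{\,1/p^m}$ be the residue field of the image of this point in the induced $T_m$-torsor, and let $E_\infty:=\bigcup E_m$. The point is rational over $E$ if and only if $c$ vanishes in $T(\bar E\otimes_E\bar E)$. This proves (a).

The image $c_m$ of $c$ in $T_m$ defines a closed immersion
\begin{equation}\label{Zm}
\Spec(E_m\otimes_{E'}E_m)\hookrightarrow T_{m,E_m}.
\end{equation}
So $\dim\Omega^1_{E_m/E'}\leqslant r$. The source and the target of $\Omega^1_{E'}\otimes E_m\to\Omega^1_{E_m}$ both have dimension $e(E')$. Hence the kernel of this map has the same dimension as $\Omega^1_{E_m/E'}$. Passing to the limit, we obtain (b).

For (c), let $C:=E_\infty^{p^\infty}\subseteq E'$. Let $R_m:=E'\otimes_{E'^{p^m}}E'$, viewed as a left $E'$-algebra. The ring $R:=\varprojlim R_m$ is a power series ring $E'[[x]]$ in $e(E')$ variables. Consider the injection
$$E_m\otimes_{E'}E_m\to R_m,\qquad a\otimes b\mapsto a^{p^m}\otimes b^{p^m}.$$
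It sends the coordinates $z^{1/p^m}$ of $c_m$ to the coordinates of a point $w_m\in\CN(R_m)$. These points are compatible, so they define a point $w\in\CN(R)$. The construction $c\mapsto w$ is injective and functorial in $\CN$, and $w$ is again a cocycle.

Let $J_m$ be the kernel of $w_m^*:E'[[z]]\to R_m$. The kernel of $w^*$ is the prime ideal $J=\bigcap J_m$. By Chevalley's lemma, for each $a$ we have
\begin{equation}\label{chev}
J_m+(z)^a=J+(z)^a\qquad\text{for all large }m.
\end{equation}

{\it The ideal $J$ is defined over $C$.} Indeed, $J_m$ is the base change of the ideal of (\ref{Zm}) along the map $E_m\to E'$, $a\mapsto a^{p^m}$. So it is defined over $E_m^{p^m}$. By (\ref{chev}), the least field of definition of the subspace $(J+(z)^a)/(z)^a$ lies in $E_\infty^{p^m}$ for all large $m$, and hence in $C$. So $J$ comes from a reduced closed formal subscheme $Z\subseteq\CN_C$.

{\it The formal scheme $Z$ is a subgroup.} Over $R\widehat\otimes_{E'}R$, we have the cocycle relation $w_{01}+w_{12}=w_{02}$. The point $(w_{01},w_{12})$ of $Z\times Z$ is given by the composite
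$$\CO(Z)\widehat\otimes_C\CO(Z)\to R\widehat\otimes_C\CO(Z)=R\widehat\otimes_{E'}(E'[[z]]/J)\to R\widehat\otimes_{E'}R.$$
Both arrows are injective, since a completed tensor product with one of these complete local rings over its coefficient field is a product of copies of the other factor. So the point $(w_{01},w_{12})$ is schematically dense in $Z\times Z$. As $w_{02}$ lies in $Z$, we see that $Z$ is stable under addition. It is stable under $[-1]=\lim[p^m-1]$ as well.

Being reduced over a perfect field, the formal group $Z$ is smooth. So it is a $p$-divisible subgroup of $\CN_C$, and it comes from $k$. The image of $w$ in $\CN/Z$ vanishes, hence so does the image of $c$. But $\chi(\log u_{E'})$ is Zariski dense in $\fn$. Therefore $Z=\CN$, that is, $J=0$.

By (\ref{chev}), there is now an $m_0$ such that $J_m\subseteq(z_1^p,\dots,z_r^p)$ for all $m>m_0$. This means that the image of (\ref{Zm}) contains the kernel of $T_m\to T_{m-1}$, which has order $p^r$. The intersection of the image with this kernel is $\Spec(E_m\otimes_{E_{m-1}}E_m)$. So $[E_m:E_{m-1}]=p^r$ for $m>m_0$.

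Comparing degrees, we see that $\Spec E_m\to\Spec E_{m_0}$ is a torsor under $\ker(T_m\to T_{m_0})$. In the limit, $\Spec E_\infty\to\Spec E_{m_0}$ is a torsor under
$$\ker(T\to T_{m_0})=\Spec k[z^{1/p^\infty}]/(z^{1/p^{m_0}}).$$
In particular, $\dim\Omega^1_{E_m/E_{m_0}}=r$ for $m>m_0$, and $\Omega^1_{E_\infty/E_{m_0}}=0$. The computation made for (b) then gives $e(E_\infty)=e(E_{m_0})-r=e(E')-r$. Finally, $\fu_{E_{m_0}}=\fu_{E'}$ because $E_{m_0}|E'$ is finite. The last assertion of (c) follows from Lemma \ref{kunneth}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
(a) We argue by induction on $e(E')$. A perfect subfield of $E$ lies in $E^{p^\infty}$, so $e(E')\geqslant1$. We may therefore assume that $\fu_E\neq\fu_{E'}$. Since $\fu_{E'}$ is nilpotent, the quotient
$$\fn:=\fu_{E'}/(\fu_E+[\fu_{E'},\fu_{E'}])$$
is non-zero. Apply Proposition \ref{split} to it. We have $E_\infty\subseteq E$, so $E_\infty^{p^\infty}\subseteq E'$ and part (c) applies. The algebra $\fu_{E_\infty}$ contains $\fu_E$ and $[\fu_{E'},\fu_{E'}]$. Hence
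$$\deg\fu_{E'}-\deg\fu_{E_\infty}\leqslant r=e(E')-e(E_\infty).$$
As $r\geqslant1$, the induction hypothesis applies to $E|E_\infty$, and (a) follows.

(b) We may assume that $A$ is defined over a finitely generated field $L\subseteq L_A$. Let $E':=(CL)^\sep$, so that $e(E')=\td(L_A/C)$ and $\deg\fu_{E'}=d(A/C)$. Apply Proposition \ref{split} repeatedly, each time to the largest commutative quotient of the monodromy algebra. A step lowers the degree of this algebra by at least $r$, and it lowers $e$ by at most $r$. We reach a purely inseparable extension $E|E'$ with
$$\fu_E=0,\qquad e(E)\geqslant\td(L_A/C)-d(A/C).$$
It remains to show that $e(E)=0$.

By Lemma \ref{lemgroup}(b), the $F$-isocrystal of $A_E$ is constant. So $A_E$ is isogenous to an abelian variety $A'$ over $E$ whose $p$-divisible group comes from $k$. Choose a polarisation on $A'$, and a level structure of level $\geqslant3$ and prime to $p$. The polarisation induces a homomorphism between constant $p$-divisible groups, which also comes from $k$.

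By the Serre-Tate theorem \cite{Ka}, the two pull-backs of these data to $E\otimes_{E^{p^m}}E$ are isomorphic, for every $m$. So the moduli point of $A'$ is rational over $E^{p^\infty}$. This field is closed, and it contains $L_A$ and $C$. It is therefore equal to $E$, and $e(E)=0$.
\end{proof}

We end with two remarks.

\begin{remark}
In \cite{Ro}, the rational points are caught by schemes of highly $p$-divisible jets, and these schemes are shown to be small by means of Galois equations and the Manin-Mumford conjecture. Here the points are caught by the condition that their periods lie in the fixed space $P(M_0)$. This condition is preserved by arbitrary isogenies and by division by $p$, which is why the abelian variety is allowed to move. The Manin-Mumford conjecture is not used. For abelian varieties, it is the case of Theorem \ref{main} where $S$ is a point and $\Gamma=0$.
\end{remark}

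\begin{remark}\label{remopen}
Theorem \ref{main} settles the Mordell-Lang part of the problem, but its conclusion about the base is in terms of monodromy. The exact analogue of Pink's conjecture would also ask that the linear families which occur come from Shimura varieties. For ordinary families over $k$, this is predicted by Chai's Tate-linear conjecture \cite{Ch}. See \cite{Ji} for cases where that conjecture is known, and for its relation with the Mumford-Tate conjecture in characteristic $p$. Apart from Corollary \ref{corSp}, we do not prove this last step.
\end{remark}

\end{document}
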